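\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
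\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Colored HOMFLY polynomial and signature]{On the colored HOMFLY polynomial \\ and the signature of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The signature of a knot is not determined by its HOMFLY polynomial, and it is not a Vassiliev invariant. We prove that the colored HOMFLY polynomial determines the Levine-Tristram signature of every oriented link, away from the zeros of the Alexander polynomial. The signature is obtained as a limit of logarithmic derivatives, in the rank variable, of the one-row colored invariants at roots of unity. The proof combines the character formula for the Markov trace on the Hecke algebras with the positivity of the Jones trace. It follows that Vassiliev invariants determine the signature of a knot, and that the signature is a pointwise limit of Vassiliev invariants. This answers a question of X.-S. Lin.
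\end{abstract}
\maketitle

\section{Introduction}

In the problem list edited by Ohtsuki \cite[Section 2.3]{Oh}, X.-S. Lin asked: ``Is the knot signature the limit of a sequence of Vassiliev invariants?'' The question tests how much classical topology is visible to quantum invariants. Their prototype is the HOMFLY polynomial, defined by $P_{\text{unknot}}=1$ and
\begin{equation}
  aP_{\CL_+}-a^{-1}P_{\CL_-}=(q-q^{-1})P_{\CL_0}.
\end{equation}
At $a=1$ it gives the Alexander polynomial $\Delta_\CL$. It does not give the signature: the knot $9_{42}$ and its mirror image have the same HOMFLY polynomial and signatures $\pm2$.

The colored HOMFLY polynomial is much richer, and a good deal is known about its algebraic structure. Lin and Zheng \cite{LZ} expressed it through characters of Hecke algebras, in a formula which separates the variable $a$ from the link. They used the formula to test the integrality conjecture of Labastida, Mari\~no, Ooguri and Vafa, of which proofs have since been given \cite{LP}\cite{LPZ}.

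Less is known about its relation to the Seifert form. The Melvin-Morton-Rozansky conjecture, proved by Bar-Natan and Garoufalidis \cite{BG}, recovers $\Delta(e^{i\theta})$ from large colors as a formal series in $\theta$. For the colored Jones polynomial, Garoufalidis and L\^e \cite{GL} turned this into a true limit when $\theta$ is small. The signature function of a knot vanishes for small $\theta$, so it does not appear there. The signature is not itself a Vassiliev invariant \cite{De}. Garoufalidis \cite{Ga} conjectured a formula for its jumps in terms of the colored Jones polynomial, for knots whose Alexander polynomial has only simple zeros on the unit circle. He verified it for torus knots and for knots with at most eight crossings.

In this paper we prove a formula for the Levine-Tristram signature $\sig_\CL$ \cite{Le}\cite{Tri} of an arbitrary oriented link. Let $H_n(\CL;q,a)$ be the reduced HOMFLY polynomial colored by the partition $(n)$, and fix a large integer $s$. Let $n,k\to\infty$ with $n/k\in(0,\frac12)$ fixed, and put $\omega=e^{2\pi in/k}$. If $\Delta_\CL(\omega)\neq0$, then
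\begin{equation}
  \frac2k\cdot\frac{a\,\partial_aH_n}{H_n}\bigg|_{q=e^{\pi i/k},\ a=q^{1-s}}
  \longrightarrow\ \sig_\CL(\omega)+\frac{2i}{\pi}\log|\Delta_\CL(\omega)|.
\end{equation}
See Theorem \ref{thm:main}. Consequently, two knots with the same Vassiliev invariants have the same signature, and Lin's question has an affirmative answer. See Theorem \ref{thm:lin}.

The theorem of Bar-Natan and Garoufalidis suggests that $H_n$ is close to $\Delta_\CL(\omega)^s$. The derivative in $s$ should then produce a logarithm of $\Delta_\CL(\omega)$, and the signature turns out to specify its branch. To prove this we replace each crossing of a braid by an operator depending on a complex parameter, so as to interpolate between $\CL$ and the unknot. Section 3 describes the expected limit, and Section 4 establishes it near the unknot. Section 5 gives a bound valid far from the unknot, for which the separation of variables in \cite{LZ} is essential. In Section 6 the two estimates are joined by analytic continuation.

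\section{Link invariants from Hecke algebras}\label{sec:hecke}

We begin by fixing notation and recalling the known results to be used. References are \cite{DJ}\cite{J2}\cite{LZ}\cite{Mo}.

Put $\{x\}=q^x-q^{-x}$, $z=\{1\}$, $[x]=\{x\}/z$ and $\delta=(a-a^{-1})/z$. Framed oriented tangles are taken modulo the relation $\CL_+-\CL_-=z\CL_0$. A positive curl contributes a factor $a$, and a split unknot a factor $\delta$. Tangles on $r$ upward strands form the Hecke algebra $\CH_r$, whose generators satisfy $g_i-g_i^{-1}=z$. The symmetrizer
\begin{equation}
  p_n=\Big(\sum_{\tau\in\Sigma_n}q^{2\ell(\tau)}\Big)^{-1}\sum_{\tau\in\Sigma_n}q^{\ell(\tau)}g_\tau\in\CH_n
\end{equation}
is an idempotent with $g_ip_n=p_ng_i=qp_n$.

1. Closing the last strand gives the $\CH_{r-1}$-bimodule map $\cl:\CH_r\to\CH_{r-1}$ with $\cl(1)=\delta$ and $\cl(g_{r-1})=a$. These values determine it, since $\CH_r=\CH_{r-1}+\CH_{r-1}g_{r-1}\CH_{r-1}$. The Markov trace is $\Tr=\cl^r$. If $[r]!\neq0$, then $\CH_r$ is a sum of matrix blocks indexed by the partitions $\lambda\vdash r$, with characters $\chi^\lambda$, and
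\begin{equation}\label{eqn:trace}
  \Tr x=\sum_{\lambda\vdash r}\chi^\lambda(x)\dim_q\lambda,\qquad
  \dim_q\lambda=\prod_{\square\in\lambda}\frac{aq^{c(\square)}-a^{-1}q^{-c(\square)}}{\{\mathrm{hook}(\square)\}}.
\end{equation}
Here $c(\square)$ is the content of a box. See \cite[Proposition 4.2]{LZ}.

2. Let $\CL$ be the closure of a braid $\beta\in B_b$ with exponent sum $e(\beta)$, and let $\beta^{(n)}\in\CH_{bn}$ be the $n$-cable of $\beta$. With $\vartheta_n=a^nq^{n(n-1)}$, put
\begin{equation}
  H_n(\CL;q,a)=\vartheta_n^{-e(\beta)}\,\Tr\big(\beta^{(n)}p_n^{\otimes b}\big)/\dim_q(n).
\end{equation}
This is the invariant $W_{\CL;(n),\dots,(n)}/W_{\text{unknot};(n)}$ of \cite{LZ}, at $t^{1/2}=q^{-1}$ and $\nu^{1/2}=a^{-1}$, multiplied by $\vartheta_n^{-2\mathrm{lk}(\CL)}$. For a knot and $a=q^N$ it is the $U_q(\mathrm{sl}_N)$ invariant of the $n$-th symmetric power, normalized to be $1$ on the unknot.

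3. If $[2n]!\ne0$, the algebra $\CA_n=p_n^{\otimes2}\CH_{2n}p_n^{\otimes2}$ is identified with the algebra of functions on $\{0,\dots,n\}$ by $f(j)=\chi^{(2n-j,j)}(f)$. By \cite[Lemma 5.3]{LZ}, the cabled crossing is
\begin{equation}\label{eqn:t}
  \sigma_1^{(n)}p_n^{\otimes2}=q^{n^2}t,\qquad t(j)=(-1)^jq^{-j(2n+1-j)}.
\end{equation}

4. The Murphy operators are $X_1=1$ and $X_{i+1}=g_iX_ig_i$. Their sum is central in $\CH_r$ and acts on the block $\lambda$ by $\sum_{\square\in\lambda}q^{2c(\square)}$. A loop encircling all $r$ strands positively equals $\delta+za\sum_iX_i$ \cite{Mo}. Summing geometric series, we find that the central element
\begin{equation}\label{eqn:Rr}
  R_r=\frac1{q^{r-2}\{r\}}\sum_{i=1}^r(q^{2i-2}-X_i)
\end{equation}
acts on the block $(r-j,j)$ by $[j][r+1-j]/[r]$. We write
\begin{equation}
  R=R_{2n}p_n^{\otimes2}\in\CA_n,\qquad r_j=R(j)=[j][2n+1-j]/[2n].
\end{equation}
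Neither $t$ nor $R$ depends on $a$.

\medskip

Consider a sequence of series in $\C[[h]]$ indexed by $n\geq1$. We call it {\em tame} if it comes from a single element of $\C[[h,y]]$ by the substitution $y=nh$. Equivalently, for every $d$ the coefficient of $h^d$ is a polynomial in $n$ of degree at most $d$. The element of $\C[[h,y]]$ is then unique, and its value at $h=0$ is the {\em symbol} of the sequence. The Melvin-Morton-Rozansky theorem for $\mathrm{sl}_N$, restricted to symmetric powers, reads as follows.

\begin{thm}[Bar-Natan-Garoufalidis \cite{BG}]\label{thm:mmr}
For a knot $K$ and an integer $N\geq2$, the sequence $H_n(K;e^h,e^{Nh})$ is tame, with symbol $\Delta_K(e^{2y})^{1-N}$.
\end{thm}

Now fix $b\geq2$, $m\geq1$ and indices $i_1,\dots,i_m\in\{1,\dots,b-1\}$. For $\be\in\Z^m$ put $|\be|=\sum_ce_c$, and let $\CL_\be$ be the closure of
\begin{equation}
  \sigma_{i_1}^{e_1}\cdots\sigma_{i_m}^{e_m}\gamma,\qquad\gamma=\sigma_1\cdots\sigma_{b-1}.
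\end{equation}
For $\be=0$ this is the unknot, and for $\be\in2\Z^m$ it is a knot. With a suitable choice of the indices, any closed $b$-strand braid is $\CL_\ve$ for some $\ve\in\{\pm1\}^m$.

\begin{defn}
For $f\in\CA_n$ let $f^{[i]}\in\CH_{bn}$ be $f$ placed on the cables $i$ and $i+1$. The {\em bracket} of $f_1,\dots,f_m\in\CA_n$ is
\begin{equation}
  \la f_1,\dots,f_m\ra=\vartheta_n^{1-b}\,
  \Tr\big(f_1^{[i_1]}\cdots f_m^{[i_m]}\gamma^{(n)}p_n^{\otimes b}\big)/\dim_q(n).
\end{equation}
We abbreviate $\la f^{d_1},\dots,f^{d_m}\ra$ to $\la f^\bd\ra$.
\end{defn}

Closing all cables but the first gives a multiple of $p_n$, and $\Tr p_n=\dim_q(n)$. So the bracket and $H_n$ are Laurent polynomials in $a$, and are defined also where $\dim_q(n)=0$.

We shall always write
\begin{equation}
  q=e^h,\qquad a=q^{1-s},\qquad\omega=q^{2n},
\end{equation}
and take powers of $q$ and $\omega$ by means of $h$. Since $q^{n^2}/\vartheta_n=\omega^{s/2}$, equation (\ref{eqn:t}) gives
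\begin{equation}\label{eqn:Hbracket}
  H_n(\CL_\be)=\omega^{s|\be|/2}\la t^\be\ra.
\end{equation}

\section{Seifert matrices and a polynomial without zeros}\label{sec:seifert}

Our convention is that the positive Hopf link has Seifert matrix $(-1)$. If $W$ is a Seifert matrix of $\CL$, then $\Delta_\CL(\omega)=\det(\omega^{-1/2}W-\omega^{1/2}W^T)$. For $|\omega|=1$, $\sig_\CL(\omega)$ is the signature of the Hermitian matrix
\begin{equation}\label{eqn:sig}
  (1-\bar\omega)W+(1-\omega)W^T=(\omega^{1/2}-\omega^{-1/2})(\omega^{-1/2}W-\omega^{1/2}W^T).
\end{equation}

For $\ve\in\{\pm1\}^m$, the usual Seifert surface of $\CL_\ve$ has $b$ discs and one band for each crossing. The discs and the bands of $\gamma$ together form a disc. The first homology therefore has a basis whose $c$-th element runs through the band of $\sigma_{i_c}^{\ve_c}$ and returns within that disc. Changing $\ve_c$ puts a full twist in a band which only this basis element passes through. So the Seifert matrix is
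\begin{equation}
  V_\ve=V-\tfrac12\diag(\ve),
\end{equation}
with $V$ a real matrix independent of $\ve$. Replacing $\ve_c$ by $0$ deletes the $c$-th row and column. With $U=\diag(u_1,\dots,u_m)$, define
\begin{equation}
  D(u)=\det\Big(\frac{1+U}2+(1-U)\,\frac{V-\omega V^T}{1+\omega}\Big).
\end{equation}
This polynomial has degree at most one in each $u_c$, and $D(1,\dots,1)=1$. Let $u^\be$ be the point with coordinates $(-\omega)^{-e_c}$.

\begin{lem}\label{lem:D}
For all $\be\in\Z^m$ we have $\Delta_{\CL_\be}(\omega)=\omega^{|\be|/2}D(u^\be)$.
\end{lem}

\begin{proof}
In each variable $e_c$, both sides satisfy the recursion $x_{e+1}-x_{e-1}=(\omega^{1/2}-\omega^{-1/2})x_e$. So we may assume $\be\in\{0,1\}^m$. If $e_c=0$, the $c$-th row of the matrix defining $D$ is the $c$-th unit vector. If $e_c=1$, that row multiplied by $\omega^{1/2}$ is the $c$-th row of $\omega^{-1/2}V_\ve-\omega^{1/2}V_\ve^T$ for $\ve=(1,\dots,1)$. The lemma follows.
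\end{proof}

\begin{lem}\label{lem:log}
Let $\omega=e^{i\theta}$ with $0<\theta<\pi$. Then $D$ has no zeros in the open polydisc $|u_c|<1$. Let $\log D$ be the branch there which tends to $0$ at $(1,\dots,1)$. For each integer $s\geq1$, the function $D^s\log D$ extends continuously to the closed polydisc. If $\ve\in\{\pm1\}^m$ and $\Delta_{\CL_\ve}(\omega)\ne0$, then
\begin{equation}\label{eqn:logD}
  \frac{i\theta}2|\ve|+\log D(u^\ve)=\log|\Delta_{\CL_\ve}(\omega)|-\frac{\pi i}2\sig_{\CL_\ve}(\omega).
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa=2\cos(\theta/2)>0$ and
\[
  B(u)=\omega^{-1/2}V-\omega^{1/2}V^T+\frac\kappa2\diag\Big(\frac{1+u_c}{1-u_c}\Big).
\]
Then $D(u)=\det B(u)\prod_c\big((1-u_c)/\kappa\big)$. The matrix $\omega^{-1/2}V-\omega^{1/2}V^T$ is skew-Hermitian. Hence in the open polydisc $B(u)$ has positive definite Hermitian part, and its eigenvalues have positive real part. So $D\ne0$ there, and with principal logarithms
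\begin{equation}\label{eqn:branch}
  \sum_c\Log\frac{1-u_c}\kappa+\tr\Log B(u)
\end{equation}
is a holomorphic logarithm of $D$. It tends to $0$ along $u=(x,\dots,x)$ as $x\uparrow1$, so it is $\log D$.

By convexity of the polydisc, $\log D$ extends continuously to boundary points where $D\neq0$. Its imaginary part is bounded, so $D^s\log D$ tends to $0$ at the other boundary points.

At $u=u^\ve$ we have $(1-u_c)/\kappa=e^{-i\ve_c\theta/2}$ and $B=\omega^{-1/2}V_\ve-\omega^{1/2}V_\ve^T$. The eigenvalues of $B$ are nonzero and purely imaginary, so (\ref{eqn:branch}) is still valid. By (\ref{eqn:sig}), the signature of $iB$ is $\sig_{\CL_\ve}(\omega)$. This gives (\ref{eqn:logD}).
\end{proof}

\section{Encircling loops and expansion near the unknot}\label{sec:moments}

In this section we study the brackets $\la R^\bd\ra$ for $\bd\in\Z_{\geq0}^m$, and write $d=|\bd|$. As in \cite{GL}, a growth estimate will convert Theorem \ref{thm:mmr} into an analytic statement. The letter $C$ stands for positive constants which may change from line to line.

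\begin{lem}\label{lem:skein}
There are functions $\Theta_\bd(h,\omega,s)$, independent of $n$ and holomorphic for $|h|<\pi$, $\omega\ne0$, $s\in\C$, such that
\begin{equation}
  z^d\{2n\}^d\la R^\bd\ra=\Theta_\bd(h,q^{2n},s).
\end{equation}
Their Taylor coefficients in $h$ are polynomials in $s$ and $\omega^{\pm1}$. For $|h|\leq1$ and $(\omega,s)$ in a compact set, we have
\begin{equation}\label{eqn:skein}
  |\Theta_\bd|\leq C^de^{Cd^2|h|}
\end{equation}
with $C$ independent of $\bd$.
\end{lem}

\begin{proof}
Let $\CE\in\CA_n$ be the encircling loop. By (\ref{eqn:Rr}),
\[
  z\{2n\}R=a^{-1}q^2\omega^{-1}\big(\delta+aq^{-1}(\omega^2-1)-\CE\big).
\]
By the binomial theorem, it suffices to prove the same assertions for $\la\CE^\bd\ra$.

Regard the exterior of the unknot $\hat\gamma$ as a thickened annulus. For a framed link $Y$ in it, let $\phi(Y)$ be the value of the union of $Y$ with the zero-framed unknot colored by $(n)$, divided by $\dim_q(n)$. This is the scalar by which $Y$ acts on $p_n$, so $\phi$ is multiplicative under stacking. The $m$ encircling loops form a fixed framed link in the exterior. If $Y_\bd$ consists of $d_c$ parallel copies of its $c$-th component, for each $c$, then $\la\CE^\bd\ra=\phi(Y_\bd)$.

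We first evaluate $\phi$ on the closure $A_l$ of $\sigma_{l-1}\cdots\sigma_1\in B_l$ and on its mirror image $\bar A_l$. Let $\mathsf H(T)=\sum_l\hat p_lT^l$ be the series of closures of symmetrizers. By \cite{Mo},
\[
  1+z\sum_{l\geq1}A_lT^l=\Big(1-z\sum_{l\geq1}\bar A_lT^l\Big)^{-1}=\mathsf H(qT)/\mathsf H(q^{-1}T).
\]
For $a=q^N$, the Hopf link formula of \cite{ML} gives $\phi(\mathsf H(T))=\prod_i(1-x_iT)^{-1}$ with $x=(q^{N-1}\omega,q^{N-3},\dots,q^{1-N})$. For the opposite orientation the $x_i$ are inverted. So $\phi$ sends the above series to
\[
  \Pi(T)=\frac{(1-aq^{-2}\omega T)(1-a^{-1}T)}{(1-a\omega T)(1-aq^{-2}T)},
\]
or, for the opposite orientation, to $\Pi(T)^{-1}$ with $q,a,\omega$ inverted. This holds for all $N$, hence for all $a$. At $h=0$ we have $\Pi=1$. It follows that $\phi(A_l)$ and $\phi(\bar A_l)$, with either orientation, are functions of $(h,\omega,s)$ of the required kind and are bounded by $C^l$. The value $\delta$ of a trivial circle is also of this kind and is bounded.

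The link $Y_\bd$ has a blackboard framed diagram in the annulus with $d$ components and at most $Cd^2$ crossings, which meets a fixed radial segment at most $Cd$ times. We resolve it as in \cite{Ja}\cite{Tu}. Start at an outermost point and follow the orientation. When a crossing is met for the first time, and on its lower strand, apply the skein relation there. Continue the walk both in the switched diagram and in the smoothed one. On returning to the starting point, start again at an outermost point of the part not yet traversed.

Each crossing is treated at most once. So a terminal diagram is determined by the set $S$ of smoothed crossings. It has coefficient $\pm z^{|S|}$ and at most $d+|S|$ components. These are stacked, and each descends from its outermost point. Such a component is isotopic to the union of a vertical segment on the outer boundary and an arc of decreasing height. Its unframed type thus depends only on its winding number $l$. It is trivial if $l=0$, and is $A_{|l|}$ or $\bar A_{|l|}$, with some orientation, if $l\ne0$.

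The numbers $|l|$ add up to at most $Cd$. The framing corrections are differences of writhes, and give a power of $a$ whose exponent is at most $Cd^2$ in absolute value. Therefore
\[
  |\phi(Y_\bd)|\leq C^de^{Cd^2|h|}\sum_S(C|z|)^{|S|}\leq C^de^{Cd^2|h|}(1+C|z|)^{Cd^2},
\]
which proves (\ref{eqn:skein}).
\end{proof}

\begin{lem}\label{lem:leading}
For $\omega\neq0,\pm1$, the function $M_\bd=\Theta_\bd/(z(\omega-\omega^{-1}))^d$ is holomorphic at $h=0$, with value
\begin{equation}\label{eqn:leading}
  M_\bd^0=\prod_c(u_c\partial_{u_c})^{d_c}\,D(u)^s\Big|_{u=(1,\dots,1)}.
\end{equation}
\end{lem}

\begin{proof}
The assertion consists of identities which are polynomial in $s$ and rational in $\omega$. We may therefore assume $s=1-N$ with $N\geq2$ an integer, and expand at $\omega=e^{2y}$, $y=0$.

The central idempotents of $\CH_{2n}$ and the scalar $\delta=[N]$ are regular at $h=0$. So for each $n$, the bracket of $\C[[h]]$-valued functions lies in $\C[[h]]$. Put $\Omega(j)=j(2n+1-j)$. For $\be\in\Z^m$ we have
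\[
  \la t^{2\be}\ra=\sum_\bd\frac{(-2\be)^\bd}{\bd!}\la(h\Omega)^\bd\ra.
\]
By Theorem \ref{thm:mmr}, equation (\ref{eqn:Hbracket}) and Lemma \ref{lem:D}, the left side is tame with symbol
\[
  D(e^{-4ye_1},\dots,e^{-4ye_m})^s=\sum_\bd\frac{(-4y\be)^\bd}{\bd!}M^0_\bd.
\]
The coefficient of $h^l$ in $\la t^{2\be}\ra$ is a polynomial in $\be$ of degree at most $l$. Its coefficients are linear combinations, independent of $n$, of its values at finitely many integer points. Hence $\la(h\Omega)^\bd\ra$ is tame with symbol $(2y)^dM^0_\bd$.

Next, with $y=nh$,
\[
  \{2n\}R=\frac{\cosh(2y+h)-\cosh\sqrt{(2y+h)^2-4h^2\Omega}}{\sinh h}
  =\sum_{l\geq1}h^{l-1}\alpha_l(h,y)(h\Omega)^l,
\]
where $\alpha_l\in\C[[h,y]]$ and $\alpha_1(0,y)=(\omega-\omega^{-1})/2y$. So $\{2n\}^d\la R^\bd\ra$ is tame with symbol $(\omega-\omega^{-1})^dM^0_\bd$. By uniqueness, the corresponding element of $\C[[h,y]]$ multiplied by $z^d$ is $\Theta_\bd(h,e^{2y},s)$.
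\end{proof}

From here until Theorem \ref{thm:main}, we fix an integer $s\geq1$ and a rational multiple $\theta\in(0,\pi)$ of $\pi$. Let $k_0$ be the denominator of $\theta/2\pi$. We let $k$ run over the sufficiently large multiples of $k_0$ and put
\begin{equation}
  n=k\theta/2\pi,\qquad h=\pi i/k.
\end{equation}
Then $\omega=e^{i\theta}$ is fixed and $2n\leq k-2$. Constants may depend on the braid word, on $\theta$ and on $s$, but not on $k$. We have
\begin{equation}\label{eqn:size}
  l/C\leq[l]\leq l\quad(0\leq l\leq2n+1),\qquad j/C\leq r_j\leq Cj\quad(0\leq j\leq n),
\end{equation}
and $r_j\to j$ for fixed $j$.

Two cases will be treated together. The pair $(\Phi_k,G)$ denotes either
\begin{equation}\label{eqn:cases}
\begin{array}{lll}
  &\Phi_k(f_1,\dots,f_m)=\la f_1,\dots,f_m\ra, & G(\zeta)=D^s(e^{-\zeta}),\\[2pt]
  \text{or}&\Phi_k(f_1,\dots,f_m)=\partial_s\la f_1,\dots,f_m\ra, & G(\zeta)=(D^s\log D)(e^{-\zeta}).
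\end{array}
\end{equation}
Here $e^{-\zeta}=(e^{-\zeta_1},\dots,e^{-\zeta_m})$. The derivative is taken with $q$ and the $f_c$ fixed, and is evaluated at our integer $s$. The function $G$ is defined when all $\re\zeta_c\geq0$, and also near $\zeta=0$. Put
\begin{equation}
  G_k(\zeta)=\Phi_k(e^{-\zeta_1R},\dots,e^{-\zeta_mR}).
\end{equation}

\begin{prop}\label{prop:local}
There are $\eta>0$ and $C$ with the following property. If all $|\zeta_c|\leq\eta$, then $|G_k(\zeta)|\leq C$. Moreover, for each such $\zeta$ and each integer $P\geq1$, there is a polynomial $Q$ of degree less than $P$ with $Q(0)=0$ and
\begin{equation}
  |G_k(\zeta)-G(\zeta)-Q(1/k)|\leq C2^{-P}\qquad\text{for all }k\geq7P.
\end{equation}
\end{prop}

\begin{proof}
Let the variable $s$ range for the moment over the disc of radius $1$ about the fixed integer. By (\ref{eqn:skein}), Lemma \ref{lem:leading} and the maximum principle, for $d\geq1$ we have
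\begin{equation}\label{eqn:moment}
  |M_\bd(h)|\leq(Cd)^d\qquad\text{if }|h|\leq1/d.
\end{equation}
We claim that the same bound holds at $h=\pi i/k$ for every $d$. Only $d>k/\pi$ needs proof, so it is enough to show $|\la(R/k)^\bd\ra|\leq C^d$ for all $\bd$.

If all $d_c\leq n$, this follows from (\ref{eqn:skein}), since then $d^2|h|\leq Cd$. In general, $R/k$ is annihilated by $\prod_{j=0}^n(x-x_j)$, where $x_j=r_j/k\in[0,C]$. By Newton interpolation, the remainder of $x^e$ modulo this polynomial is
\[
  \sum_{l\leq\min(e,n)}\mathsf h_{e-l}(x_0,\dots,x_l)\prod_{j<l}(x-x_j).
\]
Here the complete symmetric polynomial $\mathsf h_{e-l}$ has $\binom el$ monomials. So the absolute values of the coefficients of the remainder add up to at most $(1+2C)^e$. Applying this in each argument proves the claim.

Put $F_d(h)=\sum_{|\bd|=d}M_\bd(h)(-\zeta)^\bd/\bd!$. Choose $\eta$ so small that $(Cd)^d(m\eta)^d/d!\leq4^{-d}$ for all $d\geq1$. Then $|F_d|\leq4^{-d}$ for $|h|\leq1/d$ and at $h=\pi i/k$. Decreasing $\eta$ if necessary, we have
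\[
  \sum_dF_d(\pi i/k)=\la e^{-\zeta_1R},\dots,e^{-\zeta_mR}\ra,\qquad\sum_dF_d(0)=D(e^{-\zeta})^s.
\]
Both sums are bounded by $2$, and dropping the terms with $d\geq P$ changes them by at most $2\cdot4^{-P}$.

The function $\sum_{d<P}F_d$ is bounded by $2$ for $|h|\leq1/P$. So its Taylor polynomial $T$ of degree $P-1$ approximates it within $4\cdot2^{-P}$ for $|h|\leq1/(2P)$. The polynomial $Q(x)=T(\pi ix)-T(0)$ settles the first case of (\ref{eqn:cases}). Everything here is holomorphic in $s$, so Cauchy's estimate settles the second.
\end{proof}

\section{Hecke algebras at roots of unity}\label{sec:unitary}

The aim of this section is a bound for $\Phi_k$ by a power of $k$ whose exponent does not depend on $s$.

We recall the Jones algebra of index $[2]^2=4\cos^2(\pi/k)$; see \cite{J1}\cite{We}. It is a $C^*$-algebra $\CN$ with a faithful tracial state $\tr$, generated by $1$ and orthogonal projections $E_1,E_2,\dots$. Let $\CN_l$ be the subalgebra generated by $1,E_1,\dots,E_{l-1}$, and let $\EE_l$ be the trace preserving conditional expectation onto it. The following facts are standard.

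1. The map $g_i\mapsto q-[2]E_i$ defines a surjection $\jmath:\CH_r\to\CN_r$, and $\jmath(g_i)$ is unitary. For $r\leq k-2$ its kernel consists exactly of the blocks with more than two rows.

2. For $r\le k-2$, the element $J_r=\jmath(p_r)$ is an orthogonal projection of trace $[r+1]/[2]^r$.

3. The shift $S:E_i\mapsto E_{i+1}$ is isometric. We have $\EE_l(E_l)=[2]^{-2}$ and $\EE_l(S^lx)=\tr x$.

\medskip

Consider words $w$ of length $r$ in the letters $0,1,\dots,s+1$. Nonzero letters are called {\em marks}. Let $o(w)$ be the number of zeros of $w$, and $\inv(w)$ its number of inversions. On the free right $\CN$-module with basis $\{\bb_w\}$ define
\begin{equation}\label{eqn:rep}
  g_i\bb_w=\left\{\begin{array}{ll}
    \bb_w\,\jmath(g_l),\quad l=o(w_1\cdots w_i), & w_i=w_{i+1}=0,\\
    -q^{-1}\bb_w, & w_i=w_{i+1}\neq0,\\
    \bb_{w^*}, & w_i<w_{i+1},\\
    \bb_{w^*}+z\bb_w, & w_i>w_{i+1},
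  \end{array}\right.
\end{equation}
where $w^*$ is $w$ with the letters in positions $i$ and $i+1$ exchanged.

This is a representation of $\CH_r$. Indeed, the rearrangements of a weakly increasing word $w^0$ span the module induced from the corresponding parabolic subalgebra. That subalgebra acts on $\CN$ by $\jmath$ on the zeros and by $g_i\mapsto-q^{-1}$ on equal marks. We have $\bb_w=g_\tau\bb_{w^0}$, where $\tau$ is a minimal coset representative of length $\inv(w)$. The construction is the $\mathrm{gl}(2|s+1)$ matrix of Perk and Schultz \cite{PS} with its $\mathrm{gl}(2)$ part replaced by the Jones algebra; compare the gluing of Hecke symmetries in \cite{MM}.

For $x\in\CH_r$ write $x\bb_w=\sum_{w'}\bb_{w'}x_{w',w}$. The entry $x_{w',w}$ lies in $\CN_{o(w)}$, and it vanishes unless $w'$ is a rearrangement of $w$.

\begin{lem}\label{lem:partial}
Put $\mu_0=aq^{-2}$ and $\mu_\alpha=-aq^{2\alpha-5}$ for $1\leq\alpha\leq s+1$, where $a=q^{1-s}$. Then for $x\in\CH_r$,
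\begin{equation}
  (\cl x)_{w',w}=\mu_0[2]\,\EE_{o(w)}(x_{w'0,w0})+\sum_{\alpha=1}^{s+1}\mu_\alpha\,x_{w'\alpha,w\alpha}.
\end{equation}
\end{lem}

\begin{proof}
Both sides define $\CH_{r-1}$-bimodule maps, so we need only check $x=1$ and $x=g_{r-1}$. In both cases the right side is diagonal. For $1\leq\alpha\leq s+2$ we have
\[
  z\big([2]\mu_0+\mu_1+\dots+\mu_{\alpha-1}\big)=a-aq^{2\alpha-6}.
\]
For $\alpha=s+2$ this equals $a-a^{-1}$, which settles $x=1$. Let $x=g_{r-1}$. If $w$ ends in $0$, the diagonal entry is $\mu_0([2]q-1)=a$. If $w$ ends in a mark $\alpha$, it is $a-aq^{2\alpha-6}-q^{-1}\mu_\alpha=a$.
\end{proof}

Put $F=b(s+1)$ and define
\begin{equation}
  \|x\|=\max_w\sum_{w'}\|x_{w',w}\|,
\end{equation}
where $w$ runs over the words with at most $F$ marks. This is a submultiplicative seminorm on $\CH_r$. Adding vertical strands on either side of $x$ only shifts its entries, so it does not increase $\|x\|$.

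\begin{lem}\label{lem:norms}
We have:
\begin{enumerate}
\item $\|(\sigma_1^{(n)})^{\pm1}\|\leq C$ and $\|p_n\|\leq C$, hence $\|t^{\pm1}\|\leq C$;
\item $\|e^{-\zeta R}\|\leq Ce^{C|\zeta|}$ for $\re\zeta\geq0$;
\item $|f(j)|\leq\|f\|$ for $f\in\CA_n$ and $0\leq j\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (\ref{eqn:rep}), $g_i^{\pm1}\bb_w$ is a basis vector times a unitary, plus possibly $\pm z\bb_w$. The second term occurs only if $w_i$ or $w_{i+1}$ is a mark. Thus $\|g_i^{\pm1}\|\leq1+|z|$, and a product of such generators on disjoint pairs of strands has seminorm at most $(1+|z|)^F$. A cabled crossing consists of $2n-1$ such layers. Since $|z|\leq2\pi/k$, it is bounded.

Next, $p_n\bb_w=q^{\inv(w)}p_n\bb_{w^0}$. This is zero if a mark is repeated, for then some $g_i$ acts on $\bb_{w^0}$ by $-q^{-1}$. Suppose $w$ has $l$ marks, all distinct, so that $l\leq s+1$. Factor $p_n$ over the cosets of $\Sigma_{n-l}$. For every rearrangement $w'$ of $w$ this gives
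\begin{equation}\label{eqn:pn}
  (p_n)_{w',w}=Z^{-1}q^{\inv(w)+\inv(w')}J_{n-l},
\end{equation}
where $Z$ is a scalar with $|Z|=[n][n-1]\cdots[n-l+1]$. There are $n(n-1)\cdots(n-l+1)$ rearrangements, so $\|p_n\|\leq C$ by (\ref{eqn:size}).

(2) Let $w$ have length $2n$ and at most $F$ marks, and put $r=o(w)$. The number $\{2n\}=2i\sin\theta$ is fixed and nonzero. So (\ref{eqn:Rr}) gives
\[
  R_{2n}=(1+O(1/k))R_r+Y,
\]
where $Y$ is a combination of $1,X_{r+1},\dots,X_{2n}$ with bounded coefficients. Write $\bb_w=g_\tau\bb_{w^0}$. Since $R_{2n}$ is central,
\[
  R_{2n}\bb_w=(1+O(1/k))\,\bb_w\,\jmath(R_r)+g_\tau Y\bb_{w^0}.
\]
Here $\ell(\tau)\leq2nF$ and each $X_i$ is a product of at most $4n$ generators, so $\|g_\tau Y\|\leq C$. The element $\jmath(R_r)$ is central in $\CN_r$, with eigenvalues $[j][r+1-j]/[r]\in[0,Ck]$. Hence it is positive, of norm at most $Ck$.

On words with at most $F$ marks, the matrix of $R_{2n}$ is therefore $R'+R''$, where $R'$ is diagonal with positive entries and $\|R''\|\leq C$. For $\re\zeta\geq0$ we have $\|e^{-\zeta R'}\|\leq1$. The Lie product formula gives $\|e^{-\zeta R_{2n}}\|\leq e^{C|\zeta|}$. Now multiply by $p_n^{\otimes2}$.

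(3) The entry of $f$ at the word without marks is $\jmath(f)$. Since $\jmath$ is injective on the two-row blocks, $f(j)$ lies in the spectrum of $\jmath(f)$.
\end{proof}

\begin{lem}\label{lem:close}
If $2\leq l\leq b$ and $Y\in p_n^{\otimes l}\CH_{ln}p_n^{\otimes l}$, then $\|\cl^nY\|\leq2^{s+1}k\,\|Y\|$.
\end{lem}

\begin{proof}
Iterating Lemma \ref{lem:partial} gives
\[
  (\cl^nY)_{w',w}=\sum_v\mu_v[2]^{o(v)}\,\EE_{o(w)}(Y_{w'v,wv}),
\]
where $v$ runs over the words of length $n$ and $|\mu_v|=1$. A term vanishes unless the marks on each cable of $wv$ are distinct. In that case $wv$ has at most $F$ marks.

Since $Y$ absorbs $p_n$ on the last cable from both sides, (\ref{eqn:pn}) has two consequences. First, $Y_{w'v,wv}=JY_{w'v,wv}J$ with $J=S^{o(w)}J_{o(v)}$. The completely positive map $x\mapsto[2]^{o(v)}\EE_{o(w)}(JxJ)$ sends $1$ to $[o(v)+1]$, so its norm is at most $k$.

Second, $\|Y_{w'v',wv}\|$ is the same for all rearrangements $v'$ of $v$. If there are $M$ of them, then $\sum_{w'}\|Y_{w'v,wv}\|\leq\|Y\|/M$. Hence the $M$ words $v$ with a given set of marks contribute at most $k\|Y\|$ in total. There are $2^{s+1}$ sets of marks.
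\end{proof}

For $f\in\CA_n$ put
\begin{equation}
  |f|_s=\sum_{j=0}^n\frac{|f(j)|}{(1+j)^{s+1}}.
\end{equation}
By Lemma \ref{lem:norms}, $|f|_s\leq2\|f\|$. The next proposition is the key estimate.

\begin{prop}\label{prop:global}
For $f_1,\dots,f_m\in\CA_n$ and each index $c$,
\begin{equation}\label{eqn:global}
  |\Phi_k(f_1,\dots,f_m)|\leq Ck^{b-2}\,|f_c|_s\prod_{c'\neq c}\|f_{c'}\|.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $f_c(j)=0$ for $j\leq s$. Conjugation by the cable of a fixed braid moves $f_c$ to the first two cables. By cyclicity, the trace in the definition of the bracket is then $\Tr(f_c^{[1]}Y)$. Here $Y\in p_n^{\otimes b}\CH_{bn}p_n^{\otimes b}$ is a product of $p_n^{\otimes b}$, the other $f_{c'}$, and a bounded number of cabled crossings. Put $X=\cl^{(b-2)n}Y\in\CA_n$, which is a Laurent polynomial in $a$. By (\ref{eqn:trace}), for all complex values of $s$ we have
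\[
  \la f_1,\dots,f_m\ra=\vartheta_n^{1-b}\sum_jf_c(j)X(j)\Gamma_j,
\]
where
\begin{equation}\label{eqn:Gamma}
  \Gamma_j=\frac{\dim_q(2n-j,j)}{\dim_q(n)}
  =\frac{[2n-2j+1]}{[2n-j+1]}\prod_{l=n+1}^{2n-j}\frac{[l-s]}{[l]}\prod_{l=1}^j\frac{[l-1-s]}{[l]}.
\end{equation}

Return to the fixed integer $s$ and let $j>s$. The factor with $l=s+1$ in the last product vanishes. So the bracket is zero, and its derivative is
\[
  \vartheta_n^{1-b}\sum_{j>s}f_c(j)X(j)\,\partial_s\Gamma_j.
\]
In particular no derivative of $X$ occurs. By (\ref{eqn:size}),
\[
  |\partial_s\Gamma_j|=\frac{\pi/k}{\sin(\pi/k)}\cdot\frac{[2n-2j+1]}{[2n-j+1]}\cdot
  \prod_{l=0}^{s-1}\frac{[n-l]}{[2n-j-l]}\cdot\frac{[s]!}{[j]\cdots[j-s]}\leq\frac C{(1+j)^{s+1}}.
\]
Lemmas \ref{lem:norms} and \ref{lem:close} give $|X(j)|\leq Ck^{b-2}\prod_{c'\ne c}\|f_{c'}\|$. Since $|\vartheta_n|=1$, this proves (\ref{eqn:global}) in the present case.

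For general $f\in\CA_n$, let $f'$ be the linear combination of $e^{-l\eta R/s}$, $l=0,\dots,s$, which agrees with $f$ at $j=0,\dots,s$. The matrix of this linear system converges to an invertible Vandermonde matrix, because $r_j\to j$. So the coefficients are at most $C|f|_s$. Consequently
\[
  \|f'\|\leq C|f|_s,\qquad|f-f'|_s\leq C|f|_s.
\]
Replace the arguments of $\Phi_k$ by their primed versions one at a time, beginning with $f_c$. By the first case, each step changes $\Phi_k$ by at most the right side of (\ref{eqn:global}). Finally, Proposition \ref{prop:local} gives $|\Phi_k(f_1',\dots,f_m')|\leq C\prod_{c'}|f_{c'}|_s$.
\end{proof}

\section{Colored HOMFLY polynomial and signature}\label{sec:main}

Put $\Lambda=k^{1/(5b)}$. We first carry the convergence of $G_k$ from a neighborhood of $0$ to points at distance $1/\Lambda$ from the imaginary axes.

\begin{lem}\label{lem:continue}
As $k\to\infty$, the difference $G_k(\zeta)-G(\zeta)$ tends to $0$ uniformly on the set where $\re\zeta_c=1/\Lambda$ and $0\leq\im\zeta_c\leq2\pi$ for all $c$.
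\end{lem}

\begin{proof}
We compare the level $k$ with much smaller levels. Put
\[
  P=\lfloor k^{1/(4b)}\rfloor,\qquad K_1=4k_0P^2,\qquad K_2=4P^2K_1\leq16k_0k^{1/b},
\]
and let $l$ run over the multiples of $k_0$ in $[K_1,K_2]$. For large $k$ we have $7P\leq K_1\leq K_2\leq k$. Every point of $[0,1/K_1]$ is within $1/K_2$ of some $1/l$.

Let $Q$ be a polynomial of degree less than $P$ with $Q(0)=0$. Markov's inequality on $[0,1/K_1]$ gives
\[
  \sup|Q'|\leq2P^2K_1\sup|Q|=\tfrac12K_2\sup|Q|.
\]
It follows that $\sup|Q|\leq2\max_l|Q(1/l)|$, and then $|Q(1/k)|\leq(K_2/k)\max_l|Q(1/l)|$. By the Hahn-Banach theorem there are numbers $\beta_l$, independent of $Q$, with
\begin{equation}\label{eqn:extrapolate}
  Q(1/k)=\sum_l\beta_lQ(1/l),\qquad\sum_l|\beta_l|\leq K_2/k.
\end{equation}

Write $\zeta_c=1/\Lambda+2\pi ix_c$ with $0\leq x_c\leq1$. On the half disc $\CD=\{v:\re v\geq0,\ |v|\leq10\}$ define
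\[
  \zeta_c(v)=(1-x_c)/\Lambda+x_cv,\qquad\Psi_l(v)=G_l(\zeta(v))-G(\zeta(v)),
\]
and define $\Psi_k$ in the same way. The given point $\zeta$ is $\zeta(v_0)$ with $v_0=1/\Lambda+2\pi i$. By Lemma \ref{lem:log}, these functions are continuous on $\CD$ and holomorphic inside. By Proposition \ref{prop:global} and Lemma \ref{lem:norms}, $|\Psi_l|\leq Cl^{b-2}$ and $|\Psi_k|\leq Ck^{b-2}$. Hence on $\CD$
\begin{equation}\label{eqn:small}
  \Big|\sum_l\beta_l\Psi_l\Big|\leq CK_2^{b-1}/k\leq Ck^{-1/b}.
\end{equation}

Put $\Psi=\Psi_k-\sum_l\beta_l\Psi_l$, so that $|\Psi|\leq Ck^{b-2}$ on $\CD$. We may assume $\eta\leq1$. On the boundary segment $I=[-i\eta/2,i\eta/2]$ we have $|\zeta_c(v)|\leq\eta$. There Proposition \ref{prop:local} and (\ref{eqn:extrapolate}) give $|\Psi|\leq C2^{-P}$.

The harmonic measure of $I$ in $\CD$ is positive inside and vanishes on the boundary near $2\pi i$. By Hopf's lemma it is at least $1/(C\Lambda)$ at $v_0$. The two-constants theorem now gives
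\[
  |\Psi(v_0)|\leq Ck^{b-2}\,2^{-P/(C\Lambda)}.
\]
This tends to $0$, since $P/\Lambda$ grows like $k^{1/(20b)}$. Together with (\ref{eqn:small}), it proves the lemma.
\end{proof}

Next we approximate a crossing by exponentials to which this lemma applies. For a sign $\pm$ put $\zeta^\pm=i(\pi\pm\theta)$. Then $e^{-\zeta^\pm}=(-\omega)^{\mp1}$ and $0<\im\zeta^\pm<2\pi$.

\begin{lem}\label{lem:approx}
There are functions $\varphi_k^\pm$ on $[-\sqrt\Lambda,\sqrt\Lambda]$, with $\int|\varphi^\pm_k|\leq C$ and $\int\varphi^\pm_k\to1$, such that the elements
\begin{equation}
  t_\pm=\int\varphi^\pm_k(\xi)\exp\Big(-\Big(\zeta^\pm+\frac{1+i\xi}\Lambda\Big)R\Big)\,d\xi\in\CA_n
\end{equation}
satisfy $\|t_\pm\|\leq C$ and $|t^{\pm1}-t_\pm|_s\leq C\Lambda^{-s}$.
\end{lem}

\begin{proof}
By (\ref{eqn:t}), $t(j)^{\pm1}=\exp(-\zeta^\pm j\pm\pi ij(j-1)/k)$. Moreover $r_j/k=\varrho(j/k,1/k)$, where
\[
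  \varrho(x,y)=\frac{y\sin(\pi x)\sin(\theta+\pi y-\pi x)}{\sin(\pi y)\sin\theta}=x\big(1+O(|x|+|y|)\big)
\]
is holomorphic near $(0,0)$. Inverting $\varrho$ in $x$ expresses $j$ as a holomorphic function $r+O((|r|+|r|^2)/k)$ of $r=r_j$. Therefore
\[
  t(j)^{\pm1}=\exp\big(-\zeta^\pm r_j+\psi_k(r_j/\Lambda)\big)\qquad\text{if }r_j\leq2\Lambda.
\]
Here $\psi_k$ is holomorphic for $|x|<3$, is bounded there by $C\Lambda^2/k\leq C$, and vanishes at $0$.

Choose a smooth function $\chi$ with values in $[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Write
\[
  \chi(x)e^{x+\psi_k(x)}=\int_{-\infty}^\infty\varphi^\pm_k(\xi)e^{-i\xi x}\,d\xi.
\]
Each derivative of the left side is bounded uniformly in $k$. So $\varphi_k^\pm$ decreases faster than any power of $\xi$, uniformly in $k$, and its total integral is $1$.

If we integrated over the whole line, $t_\pm(j)$ would equal $\chi(r_j/\Lambda)t(j)^{\pm1}$. Restricting to $|\xi|\leq\sqrt\Lambda$ changes it by $O(\Lambda^{-s})$, uniformly in $j$. Also $\chi(r_j/\Lambda)=1$ unless $j\geq\Lambda/C$. These facts give the bound on $|t^{\pm1}-t_\pm|_s$. The bound on $\|t_\pm\|$ follows from Lemma \ref{lem:norms}.
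\end{proof}

We can now state and prove the main theorem.

\begin{thm}\label{thm:main}
Let the oriented link $\CL$ be the closure of a braid on $b\geq2$ strands, and let $s\geq5b^2$ be an integer. Let $\theta\in(0,\pi)$ be a rational multiple of $\pi$, put $\omega=e^{i\theta}$ and $\omega^{1/2}=e^{i\theta/2}$, and suppose $\Delta_\CL(\omega)\neq0$. Let $n,k\to\infty$ through integers with $2\pi n/k=\theta$. Then, evaluating at $q=e^{\pi i/k}$ and $a=q^{1-s}$, we have $\lim H_n(\CL)=\Delta_\CL(\omega)^s$ and
\begin{equation}\label{eqn:main}
  \lim\ \frac2k\cdot\frac{a\,\partial_aH_n(\CL)}{H_n(\CL)}=\sig_\CL(\omega)+\frac{2i}\pi\log|\Delta_\CL(\omega)|.
\end{equation}
\end{thm}

\begin{proof}
Write $\CL=\CL_\ve$ with $\ve\in\{\pm1\}^m$. Replace each $t^{\ve_c}$ by $t_{\ve_c}$ in turn. Proposition \ref{prop:global} and Lemmas \ref{lem:norms} and \ref{lem:approx} give
\[
  \Phi_k(t^{\ve_1},\dots,t^{\ve_m})=\Phi_k(t_{\ve_1},\dots,t_{\ve_m})+O(k^{b-2}\Lambda^{-s}).
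\]
The error tends to $0$, because $\Lambda^{-s}\leq k^{-b}$.

The first term on the right is the integral of $G_k$ against $\prod_c\varphi_k^{\ve_c}(\xi_c)$, over the points with coordinates $\zeta^{\ve_c}+(1+i\xi_c)/\Lambda$. By Lemma \ref{lem:continue} we may replace $G_k$ by $G$ in the limit. These points tend uniformly to $(\zeta^{\ve_1},\dots,\zeta^{\ve_m})$, where $G$ is continuous by Lemma \ref{lem:log}. The two cases of (\ref{eqn:cases}) thus give
\[
  \la t^\ve\ra\to D(u^\ve)^s,\qquad\partial_s\la t^\ve\ra\to D(u^\ve)^s\log D(u^\ve).
\]
By (\ref{eqn:Hbracket}), Lemma \ref{lem:D} and (\ref{eqn:logD}), we conclude that $H_n\to\Delta_\CL(\omega)^s$ and
\[
  \frac{\partial_sH_n}{H_n}\to\frac{i\theta}2|\ve|+\log D(u^\ve)=\log|\Delta_\CL(\omega)|-\frac{\pi i}2\sig_\CL(\omega).
\]
Since $\partial_s=-(\pi i/k)\,a\partial_a$, this is (\ref{eqn:main}).
\end{proof}

\begin{rem}
The first limit is in the spirit of \cite{KP}, where powers of the Alexander polynomial are obtained from the Links-Gould invariants. For a knot, the sign of $\Delta(\omega)$ records the signature only modulo $4$. It is the derivative in $s$ which recovers the integer.
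\end{rem}

For two-strand braids the theorem can be checked by hand.

\begin{exam}
Torus link $T(2,e)$. By (\ref{eqn:trace}) and (\ref{eqn:t}),
\begin{equation}
  H_n=\omega^{se/2}\sum_{j=0}^nt(j)^e\,\Gamma_j.
\end{equation}
Let $s$ be complex with $\re s>0$, and put $\kappa=2\cos(\theta/2)$. From (\ref{eqn:Gamma}) we get $\Gamma_j\to\kappa^{-s}(-1)^j\binom sj$ and $|\Gamma_j|\leq C(1+j)^{-\re s-1}$, locally uniformly in $s$. So when $\Delta(\omega)\neq0$,
\begin{equation}
  H_n\to\exp\Big(s\Big(\frac{ie\theta}2-\log\kappa+\Log\big(1-(-\omega)^{-e}\big)\Big)\Big).
\end{equation}
The imaginary part of the coefficient of $s$, multiplied by $-2/\pi$, is
\begin{equation}
  1-e+2\Big\lfloor\frac{e(\pi-\theta)}{2\pi}\Big\rfloor.
\end{equation}
This is the signature function of $T(2,e)$. For the trefoil it equals $0$ when $\theta<\pi/3$ and $-2$ when $\theta>\pi/3$.
\end{exam}

\section{On Lin's question}

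We finish with the topological consequences of Theorem \ref{thm:main}.

\begin{cor}\label{cor:determine}
Let $\CL$ and $\CL'$ be oriented links with $H_n(\CL)=H_n(\CL')$ for all $n$. Then $\sig_\CL(\omega)=\sig_{\CL'}(\omega)$ for every $\omega\ne1$ on the unit circle with $\Delta_\CL(\omega)\neq0$.
\end{cor}

\begin{proof}
Since $H_1$ is the HOMFLY polynomial, the links have the same Alexander polynomial. Apply Theorem \ref{thm:main} to both with the same $s$. This gives the assertion at roots of unity in the open upper half circle. The signature is invariant under $\omega\mapsto\bar\omega$, and it is locally constant where $\omega\ne1$ and $\Delta_\CL(\omega)\neq0$. The general case follows.
\end{proof}

For a knot $K$, let $\overline{\sig}_K(\omega)$ be the mean of the two one-sided limits of $\sig_K$ at $\omega$. Since $\Delta_K(-1)\ne0$, its value at $-1$ is the classical signature.

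\begin{thm}\label{thm:lin}
Two knots with the same rational Vassiliev invariants have the same function $\overline{\sig}$. Moreover, for each $\omega$ on the unit circle there are rational Vassiliev invariants $v_1,v_2,\dots$ such that
\begin{equation}
  \lim_{r\to\infty}v_r(K)=\overline{\sig}_K(\omega)\qquad\text{for every knot }K.
\end{equation}
In particular, the knot signature is the limit of a sequence of Vassiliev invariants.
\end{thm}

\begin{proof}
The Taylor coefficients in $h$ of $H_n(K;e^h,e^{Nh})$ are rational Vassiliev invariants \cite{BL}. Taken for all $N\geq2$, they determine the rational function $H_n(K;q,a)$. Since $\Delta_K$ has only finitely many zeros, the first assertion follows from Corollary \ref{cor:determine}.

Enumerate the knot types as $K_1,K_2,\dots$. Given $r$, choose finitely many Vassiliev invariants which separate any two of $K_1,\dots,K_r$ with different values of $\overline{\sig}(\omega)$. Some polynomial $v_r$ in these invariants, with rational coefficients, agrees with $\overline{\sig}(\omega)$ on $K_1,\dots,K_r$. Vassiliev invariants form an algebra, so $v_r$ is one of them.
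\end{proof}

It follows that the colored HOMFLY polynomial of a knot determines Lin's signed count of trace-free $\mathrm{SU}(2)$ representations, which is half the signature up to a universal sign \cite{Li}. It also determines the Levine-Tristram lower bounds for the four-genus. Since mirror image reverses the signature, it distinguishes from its mirror image every knot whose function $\overline{\sig}$ is not identically zero.

\begin{rem}
Our argument says nothing about the signature of links whose Alexander polynomial vanishes identically. It also uses the variable $a$ in an essential way, so it does not settle the question of \cite{Ga}, which concerns the colored Jones polynomial alone.
\end{rem}

\end{document}
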